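\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\MM}{\mathbb M}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
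\newcommand{\cV}{\mathcal V}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\sH}{\mathsf H}
\newcommand{\bR}{\mathbf R}
\newcommand{\brho}{\boldsymbol\rho}
\newcommand{\rbar}{\overline\rho}
\newcommand{\la}{\mathrm{la}}
\newcommand{\Fl}{\mathrm{Fl}}

\begin{document}
\title{Modularity lifting in irregular weight without large monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Kassaei's weight one modularity lifting theorem to ordinary polarized Galois representations of any dimension whose Hodge--Tate weights have multiplicity at most two. The representation may have finite image, or be induced from a field which is not CM. We deduce the Sato--Tate conjecture for elliptic curves over all quadratic extensions of totally real fields.
\end{abstract}
\maketitle

\section{Introduction}

The weight one modularity lifting theorem of Buzzard and Taylor \cite{BT} was extended by Kassaei \cite{Ka} to totally real fields in which $p$ is unramified. His restrictions at $p$ were relaxed in \cite{KST}, and removed by Pilloni--Stroh \cite{PS1} and Sasaki \cite{Sa}. These proofs glue companion overconvergent forms by means of their $q$-expansions. A second method, due to Calegari and Geraghty \cite{CG}, patches coherent cohomology. It was applied to abelian surfaces in \cite{BCGP1}.

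A third method was found by Pan \cite{Pan}, who detects forms of weight one through the Sen operator on completed cohomology. Boxer, Calegari, Gee and Pilloni \cite{BCGP2} carried it over to Siegel forms of weight two. To use it, one must compare a Galois representation $\rho$ with the Galois action on the cohomology of a Shimura variety. In higher dimension this has required $\rho$ to have large monodromy: in \cite{BCGP2} the Zariski closure of the image contains $\mathrm{Sp}_4$, and the plectic symmetry used by Jiang \cite{Ji} for Hilbert modular varieties is constructed for strongly irreducible $\rho$. The representations in Kassaei's theorem, on the other hand, turn out to have finite image.

In this article, we prove a lifting theorem in every dimension which allows such small monodromy. It covers all the Hodge--Tate weights that occur in the coherent cohomology of unitary Shimura varieties.

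The proof has three steps. First, we refine an argument of Koshikawa \cite{Ko} to show that, near $\rho$, the ordinary cohomology of a unitary Shimura variety is a free module $\cH$ over weight space. No genericity of $\rbar$ is needed for this. Next, we show that $\cH$ is the tensor product of the expected Galois representation with a Hecke module. Generically this is an argument of Nekov\'a\v r \cite{Ne}. At $\rho$ the expected representation can be very reducible, so that Galois theory does not determine the lattice $\cH$. We determine it using Wedhorn's correspondences \cite{We} in characteristic $\ell\ne p$, which, as $\ell$ varies, generate one copy of $\mathfrak{gl}_n$ for each real place. It follows that, if $\rho$ is Hodge--Tate, the fibre of $\cH$ has a one-dimensional direct summand for the horizontal action of geometric Sen theory \cite{RC}. Finally, Soergel's theory \cite{So} shows that, in the absence of classical forms, this fibre has finite injective dimension over a quadric cone. The residue field at the vertex of the cone does not have this property, and so a classical form exists.

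Our main theorem is the following. Let $\cO$ be the ring of integers in a finite extension $k$ of $\QQ_p$, and fix an isomorphism $\overline\QQ_p\cong\mathbb C$. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$, and CM fields are totally imaginary. The terms \emph{polarized} and \emph{ordinarily automorphic} are those of \cite[\S2.1]{BLGGT}; the latter refers to a cuspidal representation of regular weight.

\begin{thm}\label{main}
Let $F$ be a totally real or CM field, let $n\ge2$, and let $p>2$ be a prime with $\zeta_p\notin F$. Let $\rho:G_F\to\GL_n(\cO)$ be continuous and polarized, with multiplier $\mu$. Assume
\begin{itemize}
\item $\rho$ is ramified at only finitely many primes,
\item for every $v|p$, the representation $\rho|_{G_{F_v}}$ is Hodge--Tate and upper triangular, its diagonal characters $\chi_{v,1},\dots,\chi_{v,n}$ are pairwise distinct, and for each $\tau:F_v\to\overline\QQ_p$ their weights satisfy $h_{\tau,1}\le\dots\le h_{\tau,n}$ with no three equal,
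\item $(\rbar,\overline\mu)$ is ordinarily automorphic,
\item $\rbar(G_{F(\zeta_p)})$ is adequate in the sense of \cite{Th1},
\item $\rho$ remains absolutely irreducible over every CM extension of $F$.
\end{itemize}
Then $\rho$ is the Galois representation associated to a cuspidal automorphic representation of $\GL_n(\mathbb A_F)$.
\end{thm}

\begin{rmk}\label{compare}
If $p\ge2(n+1)$, the fourth assumption just says that $\rbar|_{G_{F(\zeta_p)}}$ is absolutely irreducible \cite[Appendix]{Th1}.

Suppose that $n=2$ and $F$ is totally real. Then the fifth assumption is automatic unless $\rho$ is induced from a character, in which case automorphy is classical. To see this, we may assume that the projective image is $A_4$, $S_4$ or $A_5$. Over a CM field, the image still contains all commutators with complex conjugations. These generate a nontrivial normal subgroup, which contains a Klein four-group.

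Thus, for $p\ge7$, the case $n=2$, $h_{\tau,i}=0$ recovers the main theorem of \cite{Ka}. In Theorem \ref{main}, $p$ may ramify in $F$, the characters need only be distinct in characteristic zero, and the positions of the repeated weights may depend on $\tau$.
\end{rmk}

The theorem also applies to representations induced from a quadratic extension which lies in no CM field. This gives the following application.

\begin{thm}\label{ST}
Let $K$ be any quadratic extension of a totally real field. The Sato--Tate conjecture holds for every elliptic curve over $K$ without complex multiplication.
\end{thm}

For totally real $K$ this is proved in \cite{BLGHT}, and for CM fields in \cite{ACC}. For the remaining fields, such as $\QQ(\sqrt[4]2)$, \cite{BCGP1} gives the potential modularity of the curve, but not that of its symmetric powers in general.

One expects every irreducible, odd, polarized, geometric representation with these weights to be automorphic. We do not prove this: ordinarity, the distinctness of the characters, and the last three assumptions of Theorem \ref{main} are all used. We rely on Mok's classification \cite{Mok}, whose remaining hypotheses are established in \cite{AGIKMS} and \cite{HD}.

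\section{Geometry of Unitary Shimura Varieties}

\subsection{Notation}\label{notation}
Until \S\ref{general}, $F$ is a CM field containing an imaginary quadratic field $F_0$ in which $p$ splits. We assume that $g=[F^+:\QQ]>1$, and that $F/F^+$ is unramified at all finite places. Let $E\subset\overline\QQ\subset\overline\QQ_p$ be the Galois closure of $F$, and put $\Gamma=G_E$ and $C=\mathbb C_p$. We assume $E\subset k$, and enlarge $k$ when convenient. Let $\Sigma$ be the set of embeddings $F\to E$ extending a fixed embedding of $F_0$. Each $\tau\in\Sigma$ turns a representation $\sigma$ of $G_F$ into a representation $\sigma^\tau$ of $\Gamma$.

Let $U$ be the quasi-split unitary group in $n$ variables for $F/F^+$, and let $G/\QQ$ be the group of similitudes with rational multiplier. Then
\[
G_k=\mathbb G_m\times\prod_{\tau\in\Sigma}\GL_n,\qquad G(\QQ_p)=\QQ_p^\times\times\prod_v\GL_n(F_v),
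\]
where $v$ runs over the places induced by $\Sigma$. Let $B=TN$ be the upper triangular Borel subgroup of $G_{\QQ_p}$, $W$ the absolute Weyl group, and $\varrho$ half the sum of the positive roots. Let $X_K$ be the PEL moduli space of level $K$, and $d$ its dimension. The centralizer of the Hodge cocharacter is $M=\mathbb G_m\times\prod_\tau(\GL_a\times\GL_{n-a})$, where $a=\lfloor n/2\rfloor$.

Let $S$ be a finite set of primes containing $p$ and those ramified in $F$. Fix a neat level $K^p$ which is hyperspecial outside $S$, and let $\widetilde H^i$ be the completed cohomology of level $K^p$ with coefficients in $k$. Let $\TT^S$ be the spherical Hecke $\cO$-algebra at the primes outside $S$ which split in $F_0$. For a place $w$ above such a prime, let $P_w\in\TT^S[X]$ be the usual Hecke polynomial of degree $n$. An eigensystem $x$ is \emph{attached} to $\sigma$ if $x(P_w)$ is the characteristic polynomial of $\sigma(\mathrm{Frob}_w)$ for all such $w$.

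We fix an absolutely irreducible $\rbar$. A subscript $\m$ denotes the sum of the localizations at the maximal ideals attached to $\rbar$.

\subsection{The boundary and coherent cohomology}
For an automorphic vector bundle $\cV$, let $\cV^{\rm sub}\subset\cV^{\rm can}$ be its two extensions to a toroidal compactification. We call an eigensystem \emph{classical} if it occurs in the cohomology of some $\cV^{\rm can}$ at some level $K^pK_p$.

\begin{lem}\label{boundary}
An eigensystem which occurs in the $\overline{\mathbb F}_p$-cohomology of the Borel--Serre boundary, or in the cohomology of $\cV^{\rm can}/\cV^{\rm sub}$, is attached to a reducible representation.
\end{lem}

\begin{proof}
Such an eigensystem is pulled back by the Satake map from a proper Levi subgroup $\prod_j\mathrm{Res}_{F/\QQ}\GL_{n_j}\times G'$, where $G'$ is a smaller similitude group. In the first case this follows from the stratification of the boundary, as in \cite[\S2.4]{ACC}, and in the second from \cite[\S3.2]{HZ}. On the linear factors it occurs in Betti cohomology, and on $G'$ it occurs in Betti or coherent cohomology, respectively. By \cite{Sch}, \cite{PS2} and the base change of \cite{Sh}, the factors have Galois representations $\sigma_j$ and $\sigma'$. Our eigensystem is attached to a sum of twists of $\sigma'$, the $\sigma_j$, and their conjugate duals.
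\end{proof}

Over a totally real or CM field, call a cuspidal representation of $\GL_n$ \emph{good} if it is algebraic, essentially (conjugate) self-dual, weakly regular and odd, in the sense of \cite[\S9.1]{FP}. Weak regularity means that no entry of the infinitesimal character occurs more than twice at any embedding. Oddness prescribes which Asai (or symmetric or exterior square) $L$-function has a pole at $s=1$. A good representation has a Galois representation, compatible with it at almost all places (\cite[\S9]{FP}, \cite[Theorem 6.11.2]{BP}). From now on, \emph{automorphic} means associated to a good representation.

\begin{lem}\label{transfer}
If a classical eigensystem is attached to an absolutely irreducible $\rho$, then $\rho$ is automorphic.
\end{lem}

\begin{proof}
By Lemma \ref{boundary}, the eigensystem occurs in the image of $H^*(\cV^{\rm sub})\to H^*(\cV^{\rm can})$, and hence in the discrete spectrum \cite{Ha}. The infinitesimal character lies in $X^*(T)+\varrho$ and has a conjugate which is regular for $M$, so its multiplicities are at most two. Restrict to $U$, and let $\boxplus\,\Pi_i\boxtimes[m_i]$ be the parameter given by \cite[Theorem 2.5.2]{Mok}. The sign condition in the definition of a parameter says that a suitable twist of each $\Pi_i$ is good. So each $\Pi_i$ has a Galois representation, up to twist. As $\rho$ is irreducible, the Chebotarev density theorem shows that there is only one term, with $m_i=1$, and that it is associated to $\rho$.
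\end{proof}

\subsection{Geometry at a split prime $\ell\neq p$}
Let $\ell\notin S$ split completely in $F$, and let $\gamma\in\Gamma$ be a Frobenius element above $\ell$. The spherical Hecke $k$-algebra $\mathrm H_G$ at $\ell$ consists of the Laurent polynomials in variables $t_0$ and $t_{\tau,i}$ which are symmetric in $i$ for each $\tau$. Here $t_0$ is the action of a central element of $(F_0\otimes\QQ_\ell)^\times$. The $t_{\tau,i}$ are the roots of $P_w$, where $w$ is the place determined by $\tau$ and $\gamma$.

The Satake map embeds $\mathrm H_G$ in the Hecke algebra $\mathrm H_M$ of $M$. For $m\in\{a,n-a\}$, the Weyl conjugates $\varphi_I$ of an element $\varphi\in\mathrm H_M$ are indexed by the families $I=(I_\tau)$ of $m$-element subsets of $\{1,\dots,n\}$.

\begin{prop}[Wedhorn]\label{wedhorn}
The action of $\mathrm H_G$ on $\widetilde H^d$ extends to an action of $\mathrm H_M$ by continuous operators commuting with $\TT^S$ and $G(\QQ_p)$. The element $\gamma$ acts as the element of $\mathrm H_M$ with conjugates
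\[
c_\gamma\prod_\tau\prod_{i\in I_\tau}t_{\tau,i}.
\]
Here $c_\gamma$ is a monomial in $\ell$, $t_0$ and the products $\prod_it_{\tau,i}$. Its exponents, and $m$, do not depend on $\ell$.
\end{prop}

Indeed, it is shown in \cite{We} that the ordinary locus is dense in the special fibre of the moduli space of $\ell$-power isogenies, and that the reduction of Hecke correspondences factors through a homomorphism from $\mathrm H_M$ to the ring of its top-dimensional cycles, with multiplication by $\ell$ inverted. For the action of these cycles on cohomology, see \cite[Appendix]{Ne} or \cite{Lee}. The cycles pull back to one another as the level at $p$ shrinks. Their denominators are therefore bounded, and they act on $\widetilde H^d$. The value of $m$ and the exponents depend on sign conventions, and will play no role.

Put $\Delta_\ell=\prod_\tau\prod_{i\ne j}(t_{\tau,i}-\ell t_{\tau,j})\in\TT^S$. The next result is a uniform version of the vanishing theorems of \cite{CS}, \cite{Ko}, \cite{HL}, \cite{YZ}, which concern the maximal ideals not containing $\Delta_\ell$. We follow Koshikawa's method.

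\begin{prop}\label{vanishing}
There is a power $\Delta$ of $p\Delta_\ell$ with the following property. For every $K=K^pK_p$ and every finite $\cO[K_p]$-module $\cL$, it kills $H^i(X_K,\cL)$ for $i<d$ and $H^i_c(X_K,\cL)$ for $i>d$.
\end{prop}

\begin{proof}
Let $A=\cO/p^j$, and let $X_\infty$ be the tower obtained from $X_K$ by shrinking the level at $\ell$. We use Mantovan's formula in the form of \cite[Theorem 1.13]{HL}. It says that $R\Gamma_c(X_\infty,A)$ has a finite filtration indexed by the Newton strata $b$. The piece indexed by $b$ is obtained from a complex of smooth representations of $J_b(\QQ_\ell)$ by extending by zero to $\mathrm{Bun}_G$, applying a geometric Hecke operator, and restricting to the trivial stratum. The ordinary piece is parabolically induced from the cohomology of a sheaf on a partially compactified Igusa variety, which is affine of dimension $d$. It therefore lies in degrees at most $d$. (The coefficients in \cite{HL} are $\overline{\mathbb F}_p$. Both assertions follow from the description of the Hodge--Tate period map in \cite{Zh} by excision, base change and Artin vanishing, and these hold equally for $A$.)

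In the spectral Bernstein centre over $k$, let $e_0$ be the idempotent of the parameters with unramified semisimplification. Choose $c\geq 0$ such that $z=p^ce_0\Delta_\ell$ is defined over $\cO$. By \cite[\S IX.5]{FS}, $z$ acts on sheaves on $\mathrm{Bun}_G$, compatibly with the geometric Hecke operators. On the stratum $b$ it acts through an element $z_b$ of the Bernstein centre of $J_b(\QQ_\ell)$ over $\cO$. The value of $z_b$ on an irreducible representation in characteristic zero is given by the usual local Langlands correspondence (\cite[\S IX.7]{FS}, \cite{HKW}).

If $b$ is not ordinary, then $J_b$ has a factor $\GL_r(D)$, with $D$ a noncommutative division algebra. A parameter of this factor with unramified semisimplification contains a Steinberg block, and so has two Frobenius eigenvalues with ratio $\ell$. Thus $z_b$ vanishes on all irreducible representations in characteristic zero. Since the centre is reduced and $\cO$-torsion free, $z_b=0$.

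It follows that a power of $z$, bounded by the number of strata, kills $H^i_c(X_\infty,A)$ for $i>d$. Passing to contragredients multiplies $z$ by a unit, so by Poincar\'e duality the same holds for $H^i(X_\infty,A)$ with $i<d$. Now apply the Hochschild--Serre spectral sequence for the hyperspecial subgroup at $\ell$, and then resolve $\cL$ by sums of modules coinduced from $A$ on an open subgroup of $K_p$. Each of these two steps multiplies the exponent by at most $d$. This proves the assertion about $H^i$, and the other follows by duality.
\end{proof}

\subsection{$p$-adic geometry}
Let $\g=\Lie G_C$, and let $\Fl$ be the flag variety over $C$ which receives the Hodge--Tate period map, with its Zariski topology. Let $\mathfrak n^0\subset\cO_\Fl\otimes\g$ be the bundle of nilradicals. Let $\cD$ be the quotient of the sheaf of algebras $\cO_\Fl\otimes U(\g)$ by the ideal which $\mathfrak n^0$ generates.

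Write $Z_G$ and $Z_M$ for the centres of the enveloping algebras of $\g$ and $\Lie M_C$. The natural map $Z_G\to\cD$ factors through the Harish-Chandra map $Z_G\to Z_M$ and a central embedding $Z_M\to\cD$, over which $\cD$ is flat. We parametrize characters so that the first map corresponds to the projection $\mathfrak t^*/W_M\to\mathfrak t^*/W$. A character of $Z_M$ is \emph{$M$-regular} if its stabilizer in $W_M$ is trivial. A representation $V$ of $M$ defines an automorphic bundle $\cV_V$, and an equivariant bundle $\cE_V$ on $\Fl$, which is a $\cD$-module.

Let $\mathcal X$ be the inverse limit, over all levels and cone decompositions, of the topological spaces of the adic toroidal compactifications over $C$. It is a spectral space of finite cohomological dimension, with an action of $G(\mathbb A_f)$. We take inverse images of sheaves along the period map $\mathcal X\to\Fl$ without changing notation. Let $\cF$ be the direct limit of the sheaves of $G(\QQ_p)$-locally analytic functions.

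All the sheaves we use on $\mathcal X$ have a smooth action of $G(\mathbb A_f^p)$. We write $\bR$ for the derived functor of $K^p$-invariant global sections. It takes values in complexes of $\TT^S$-modules and commutes with filtered colimits.

\begin{thm}\label{sen}
\begin{enumerate}
\item $\cF$ is a $\cD$-module, and $H^i\bR(\cF)=(\widetilde H^i\widehat\otimes_kC)^\la$. In particular, $Z_M$ acts on this space, commuting with $\TT^S$ and $G(\QQ_p)$.
\item The Sen operator of this space is, up to sign, the element of $Z_M$ given by the derivative of the Hodge cocharacter.
\item The Lie algebra cohomology sheaf $H^j(\g,\cF\otimes\cE_V)$ is the direct limit over all levels of $\cV_V^{\rm can}\otimes\Omega^j(\log)$.
\end{enumerate}
\end{thm}

Parts (1) and (2) are \cite[Theorems 1.1.8--1.1.10]{RC}. Part (3), which rests on the same computation of the geometric Sen operator, is the description of the functor $VB$ in \cite[\S4.5]{BCGP2}.

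\section{Soergel Modules and translation}

\subsection{A quadric cone}\label{cone}
Let $\lambda\in X^*(T)$ be such that $\nu=\lambda+\varrho$ is dominant, possibly singular. Let $P_\nu$ be the projective cover, in the BGG category, of the simple Verma module with infinitesimal character $\nu$. It is filtered by the Verma modules of highest weights $\lambda'\in W\nu-\varrho$. Each occurs once, and the one with $\lambda'=\lambda$ is a submodule. Let $V$ be the irreducible representation of $G_C$ with extremal weight $\lambda$. Then $P:=P_\varrho$ is the summand of $P_\nu\otimes V^\vee$ in the principal block.

Let $\mathsf S$ be the symmetric algebra of the Cartan subalgebra of $[\g,\g]$. Soergel \cite{So} proved that $Z_G$ surjects onto $\End(P)\cong\mathsf S/(\mathsf S^W_+)$. He also proved that the functor $\mathbb V=\Hom(P,-)$ takes the wall-crossing functor $\theta_s$ to $\mathsf S\otimes_{\mathsf S^s}-$. Let $f\in\mathsf S^W$ be the Killing form, and put $R=\mathsf S/(f)$. Then $R$ acts on $P$. We regard $C$ as the residue field of $R$ at the origin. This point is singular, so $\Ext^i_R(C,C)\ne0$ for all $i\ge0$.

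\begin{lem}\label{soergel}
For $i>\dim R$, all composition factors of the $\g$-module $\mathrm{Tor}_i^R(C,P)$ are trivial.
\end{lem}

\begin{proof}
Let $J$ be the injective hull of a nontrivial simple module in the principal block. The multiplicity of that simple module is the dimension of $\Ext^i_R(C,\mathbb VJ)$. The simple module is not killed by some $\theta_s$, so it embeds in $\theta_sJ$, and $J$ is a summand of $\theta_sJ$. Hence $\mathbb VJ$ is a summand of $R\otimes_{R_s}\mathbb VJ$, where $R_s=\mathsf S^s/(f)$.

If $\alpha$ is the coroot of $s$, then $\mathsf S^s$ is a polynomial ring in $\alpha^2$ and the $s$-invariant linear forms. The coefficient of $\alpha^2$ in $f$ is a nonzero constant, so $R_s$ is a polynomial ring. As $R$ is free over $R_s$, the $R$-module $\mathbb VJ$ has finite projective dimension. As $R$ is Gorenstein, it has injective dimension at most $\dim R$.
\end{proof}

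\subsection{Translation of $\cF$}
The ring $Z_M$ is finite over $Z_G$, so it acts on $\Ext^b_\g(P_\nu,\bR\cF)$ through an Artinian quotient. We denote generalized eigenspaces by subscripts. All $\Ext$ groups are taken over $U(\g)$.

\begin{prop}\label{translation}
Let $\kappa\in W\nu$ be $M$-regular. There is a bounded complex $\bR'$ of $U(\g)\otimes\TT^S$-modules with the following properties.
\begin{enumerate}
\item The localization of $H^*(\g,\bR')$ at any non-classical eigensystem is zero.
\item There are $\TT^S$-linear isomorphisms $\Ext^b_\g(P,\bR')\cong\Ext^b_\g(P_\nu,\bR\cF)_\kappa$, under which each element of $R$ acts as an element of $Z_M$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $z_1,\dots,z_s$ be coordinates on $\Spec Z_M$ centred at $\kappa$, and let $\check C=\bigotimes_i[Z_M\to Z_M[1/z_i]]$. Tensor the bar resolution of the $\cD$-module $\cF$, which is flat over $Z_M$, with $H^s(\check C)[-s]$, and truncate. This gives a bounded complex $\cG$ of $\cD$-modules with generalized character $\kappa$, quasi-isomorphic to $\check C\otimes_{Z_M}\cF$. We have
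\begin{equation}\label{torsion}
\Ext^b_\g(P_\nu,\bR\cG)=\Ext^b_\g(P_\nu,\bR\cF)_\kappa.
\end{equation}

Write $\kappa=w\nu$ and put $\kappa'=w\varrho$. These lie in the same open chamber for $W_M$. Let $V_0$ be the irreducible representation of $M$ with extremal weight $\kappa-\kappa'=w\lambda$, and put
\[
\cG'=(\cG\otimes\cE_{V_0}^\vee)_{\kappa'},\qquad\bR'=\bR(\cG').
\]
Since $\cG'$ is a summand of a complex quasi-isomorphic to $\check C\otimes\cF\otimes\cE_{V_0}^\vee$, part (1) follows from Theorem \ref{sen}(3).

A local section of $G_C\to\Fl$ makes every $\cD$-module into a sheaf of $\Lie M$-modules. It turns $\cG\mapsto\cG'$ into the translation functor from $\kappa$ to $\kappa'$. This functor is an equivalence between the categories of all modules with these generalized characters \cite[Theorem 4.1]{BG}. Hence the evaluation map $(\cG'\otimes\cE_{V_0})_\kappa\to\cG$ is an isomorphism. The equivalence also identifies the centres of the two categories, which are the completions of $Z_M$ at $\kappa$ and $\kappa'$.

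The complex $\cG'\otimes_CV$ has a $\g$-stable filtration with quotients $\cG'\otimes\cE_{V_j}$, where the $V_j$ are the irreducible constituents of $V|_M$. By Kostant's theorem (see \cite{BG}), the characters of $Z_M$ in these quotients have the form $w(\varrho+\beta)$, where $w\beta$ is a weight of $V_j$. Suppose that $\varrho+\beta=y\nu$, with $y\in W$. As $\varrho$ is strictly dominant, $|y\nu-\varrho|\ge|\nu-\varrho|$, with equality only if $y\nu=\nu$. But $|\beta|\le|\lambda|$, and so $\beta=\lambda$. The weight $w\lambda$ occurs once in $V$, in the constituent $V_0$.

Therefore the summand of $\cG'\otimes V$ with $Z_G$-character $\nu$ is $(\cG'\otimes\cE_{V_0})_\kappa\cong\cG$. Consequently
\[
\Ext^b_\g(P,\bR')=\Ext^b_\g(P_\nu\otimes V^\vee,\bR')=\Ext^b_\g(P_\nu,\bR(\cG'\otimes V))=\Ext^b_\g(P_\nu,\bR\cG),
\]
and we apply (\ref{torsion}). Finally, an element of $R$ acts on $P$ as some $z\in Z_G$. On $\Ext$ groups we may let $z$ act through $\cG'$ instead, and there it comes from an element of the completion of $Z_M$ acting on $\cG$.
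\end{proof}

\section{Ordinary $p$-adic Automorphic Forms}

From now until the end of \S\ref{result}, $\rho$ is as in Theorem \ref{main}, is unramified outside $S$, and satisfies $\rho^c\cong\rho^\vee\epsilon^{1-n}$.

\begin{lem}
There is a prime $\ell\notin S$, split completely in $F$, such that $\Delta_\ell$ does not vanish on the Frobenius eigenvalues of $\rho$.
\end{lem}

\begin{proof}
Since $E$ is CM, each $\rho^\tau$ is absolutely irreducible. So the Zariski closure of the image of $\Gamma$ under $\epsilon\oplus\bigoplus\rho^\tau$ is reductive. The character $\epsilon$ has infinite order, and hence is nontrivial on some central element. This element is a scalar in each $\rho^\tau$. Thus the regular function $\prod_\tau\prod_{i\ne j}(t_{\tau,i}-\epsilon^{-1}t_{\tau,j})$ is not identically zero on the group, and we apply the Chebotarev density theorem.
\end{proof}

Fix such an $\ell$, and let $\Delta$ be as in Proposition \ref{vanishing}. Put $\sH=\widetilde H^d_\m$. Let $\lambda\in X^*(T)$ be trivial on $\mathbb G_m$ and have entries $\lambda_{\tau,i}=i-1-h_{\tau,i}$. Then $\nu=\lambda+\varrho$ has entries $(n-1)/2-h_{\tau,i}$, and is dominant.

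Let $N_0=N(\ZZ_p)$. Let $K_1$ be the group of elements of $G(\ZZ_p)$ which are congruent modulo $p^c$ to an element of $N_0$, and put $T_1=T(\QQ_p)\cap K_1$ and $B_1=T_1N_0$. Hodge--Tate characters are locally algebraic, so we may choose $c\ge1$ such that the characters $(\chi_{v,i}\epsilon^{i-1})\circ\mathrm{Art}_{F_v}$ agree on $T_1$ with the components of $\lambda$.

\begin{lem}\label{injective}
The element $\Delta$ kills $\widetilde H^i$ for $i<d$, and $\widetilde H^i_\m$ for $i>d$. After we replace $\Delta$ by a power, its action on $\sH$ factors, $K_1$-equivariantly, through a finite sum of copies of $C^0(K_1,k)$.
\end{lem}

\begin{proof}
By Lemma \ref{boundary} and Proposition \ref{vanishing}, $\Delta$ kills $H^i(X_{K^pK_1},\cL)_\m$ for $i\ne d$ and finite $\cL$. Passing to limits, we obtain the first assertion. We also find that $\Delta$ kills the completed homology $\widetilde H_{i,\m}$ for $i\ne d$, and that $\cL$ may be any finitely generated $\cO[\![K_1]\!]$-module. The spectral sequence
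\[
\Ext^i_{\cO[\![K_1]\!]}(\widetilde H_{j,\m},\cL)\Longrightarrow H^{i+j}(X_{K^pK_1},\cL)_\m
\]
shows that a power of $\Delta$ kills $\Ext^1(\widetilde H_{d,\m},\cL)$. Take $\cL$ to be the kernel of a surjection from a finite free module onto $\widetilde H_{d,\m}$. Then this power of $\Delta$ factors through the free module, and we dualize.
\end{proof}

For $t\in T(\QQ_p)$ contracting $N_0$, let $U_t=\sum_{u\in N_0/tN_0t^{-1}}ut$. From now on, $t$ is the element with components $\mathrm{diag}(p^{n-1},\dots,p,1)$. Let $e=\lim U_t^{j!}$ be the ordinary projector on $\sH^{N_0}$. The dual $\MM_0$ of the unit ball of $e\sH^{N_0}$ is finitely generated over $\Lambda_0=\cO[\![T_1]\!]$, and the $U$-operators define an action of $T(\QQ_p)$ on it \cite{Em2}.

For a finite-dimensional continuous representation $Y$ of $T_1$, put
\[
\sH(Y)=\Hom_{B_1}(Y,\sH),\qquad\sH^\la(Y)=\Hom_{B_1}(Y,(\sH\widehat\otimes C)^\la).
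\]
Then $e\sH(Y)$ is the dual of the finite-dimensional space $\MM_0\otimes_{\Lambda_0}Y$.

\begin{lem}\label{riesz}
There is a $U_t$-stable decomposition $\sH^\la(Y)=A^0\oplus A^+$ such that $\Delta\,e\sH(Y)_C\subset A^0\subset e\sH(Y)_C$, and $U_t-b$ is bijective on $A^+$ whenever $|b|\ge1$.
\end{lem}

\begin{proof}
The space $\sH^\la(Y)$ is the union of the Banach spaces of maps which are analytic of a given radius under the opposite unipotent group. For small radii, $U_t$ improves the radius and so is compact (cf.\ \cite[\S4.2]{Em1}). By Riesz theory, each of these spaces is the sum of a finite-dimensional space, on which the eigenvalues have absolute value at least $1$, and a space on which the spectral radius is less than $1$. The projector $e$ is the identity on the first summand and zero on the second. Taking unions gives the decomposition, with $A^0=e\sH^\la(Y)$. By Lemma \ref{injective}, $\Delta\sH(Y)$ lies in the closure of $\sH^\la(Y)$. Applying $e$ gives the remaining inclusion.
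\end{proof}

For a representation $\sigma$ of rank $n$ of a group $D$, and characters $\chi_1,\dots,\chi_n$ of $D$, consider the identities
\begin{equation}\label{ordinary}
\mathrm{tr}\,\sigma=\sum_i\chi_i,\qquad(\sigma(d_1)-\chi_1(d_1))\cdots(\sigma(d_n)-\chi_n(d_n))=0\quad(d_i\in D).
\end{equation}

\begin{lem}\label{flag}
Suppose that the coefficient ring $A$ is local with residue field of characteristic zero, and that the $\chi_i$ are residually distinct. Then (\ref{ordinary}) holds if and only if $\sigma$ has a stable flag with quotients $\chi_1,\dots,\chi_n$. This flag is unique.
\end{lem}

\begin{proof}
A flag clearly gives the identities. Conversely, choose $u\in A[D]$ such that the $\chi_i(u)$ are residually distinct. Let $e_i$ be the Lagrange polynomials in $u$ with $\chi_j(e_i)=\delta_{ij}$. By (\ref{ordinary}), they act as orthogonal idempotents of rank one. Let $J_i\subset A[D]$ be the kernel of $\chi_i$. For $i>j$ we have $\sigma(e_i)\in\sigma(J_1\cdots J_{i-1})$ and $\sigma(e_j)\in\sigma(J_i\cdots J_n)$, so $\sigma(e_iA[D]e_j)=0$. The images of the $e_1+\dots+e_i$ therefore form a flag as required. Considering the action of $u$ shows that it is the only one.
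\end{proof}

Let $\MM$ be the quotient of $\MM_0$ by its $\Delta$-power torsion. Let $\TT\subset\End_{\Lambda_0}(\MM)$ be the $\Lambda_0$-algebra generated by $\TT^S$ and $T(\QQ_p)$. Define $\boldsymbol\chi_{v,i}:G_{F_v}\to\TT^\times$ by requiring that $(\boldsymbol\chi_{v,i}\epsilon^{i-1})\circ\mathrm{Art}_{F_v}$ give the action of the $(v,i)$-th factor of $T(\QQ_p)$.

\begin{prop}\label{hida}
The module $\MM[1/\Delta]$ is flat over $\Lambda_0$. The algebra $\TT$ is reduced, and is finite and torsion-free over $\Lambda_0$. Its tautological eigensystem is attached to a representation $\brho:G_F\to\GL_n(\TT)$, whose restriction to each $G_{F_v}$ satisfies (\ref{ordinary}) with the characters $\boldsymbol\chi_{v,i}$.
\end{prop}

\begin{proof}
By Lemma \ref{injective}, the functor $Y\mapsto e\sH(Y)[1/\Delta]$ is exact. The local criterion for flatness, applied at the closed points of $\Spec\TT[1/\Delta]$, gives the first assertion. Hence $\MM$ and $\TT$ are torsion-free.

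Let $\lambda'$ be a regular dominant weight. By Hida's control theorem and Lemma \ref{injective}, the map
\begin{equation}\label{control}
eH^d(X_{K^pK_1},V_{\lambda'}^\vee)_\m\longrightarrow e\sH(\lambda')
\end{equation}
is an isomorphism after inverting $\Delta$. By Lemma \ref{boundary}, the source comes from the discrete spectrum. By \cite{Sh} and the irreducibility of $\rbar$, the base changes are cuspidal. They are ordinary of regular weight. So the ordinary part of each local component at $p$ is a line, and the Galois representations are triangular at $p$ with the stated characters (\cite{Ge}, \cite[\S2]{Th2}). In particular $\TT$ acts semisimply on these fibres.

The weights $\lambda'$ are Zariski dense in the open subset of $\Spec\Lambda_0$ where $\MM$ is locally free and $\Delta$ is invertible. Hence $\TT$ embeds in the product of the corresponding residue fields. The Galois representations glue because $\rbar$ is absolutely irreducible, and (\ref{ordinary}) holds by density.
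\end{proof}

\section{The Galois action}\label{galois}

In this section, we assume given a homomorphism $x:\TT\to\cO$ of weight $\lambda$, at which $\brho$ and the $\boldsymbol\chi_{v,i}$ specialize to $\rho$ and the $\chi_{v,i}$. Note that $x(\Delta)\ne0$. Put $\HH=\Hom_{\Lambda_0}(\MM,\Lambda_0)$. The group $\Gamma$ acts on $\HH$, and the algebras $\mathrm H_M$ act on $\HH[1/p]$.

\subsection{The generic monodromy}

\begin{lem}\label{monodromy}
Let $\eta$ be a minimal prime of $\TT$ contained in $\ker x$. The image of $\Gamma$ under $(\brho_\eta^\tau)_{\tau\in\Sigma}$ is Zariski dense in $\prod_\tau\GL_n$.
\end{lem}

\begin{proof}
We work over an algebraic closure of the residue field of $\eta$. Each $\brho_\eta^\tau$ is irreducible, because $\rho^\tau$ is, and so the Zariski closure is reductive. By Lemma \ref{flag}, the decomposition group of $\Gamma$ at $p$ acts triangularly. Its $gn$ diagonal characters are multiplicatively independent, since their Hodge--Tate weights at classical points satisfy no linear relation. So the closure has maximal rank, and its identity component is a product of block diagonal subgroups.

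Suppose that there is more than one block in the factor $\tau$. Then $\brho_\eta^\tau$ is induced from the stabilizer $G_{E'}$ of a block, where $E'\ne E$. By properness of the Grassmannian, every specialization of $\brho^\tau_\eta$ has a $G_{E'}$-stable subspace of dimension $n/[E':E]$.

Choose a classical point $y$ on this component such that $\brho_y^\tau$ is absolutely irreducible, and distinct subsets of its $\tau$-weights of the same size have distinct sums. These are nonempty open conditions. If $\sigma$ is the stable subspace at $y$, then $\brho_y^\tau=\Ind\sigma$ by Frobenius reciprocity. Hence $\det\sigma$ is a Hodge--Tate character with distinct weights at the embeddings of $E'$ extending the given embedding of $E$. Such a character comes from an algebraic Hecke character, so its weight at an embedding depends only on the restriction to the maximal CM subfield (see \cite{Se}). It follows that $E'$ is a CM field. But $\rho^\tau$ is reducible on $G_{E'}$, contrary to the last assumption of Theorem \ref{main}.
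\end{proof}

\subsection{The lattice}
Let $\TT_x$ and $\HH_x$ denote the localizations at $\ker x$, and put $\mathbf r=\bigotimes_\tau\bigwedge^m\brho^\tau$. Let $D_\tau:\mathfrak{gl}_n\to\End(\mathbf r)$ be the Lie algebra action on the factor $\tau$.

\begin{prop}\label{morita}
There are a character $\psi:\Gamma\to\TT^\times$, a nonzero finite $\TT_x$-module $\mathcal M$, and an isomorphism of $\TT_x[\Gamma]$-modules $\HH_x\cong\psi\otimes\mathbf r\otimes\mathcal M$.
\end{prop}

\begin{proof}
The group $\mathbb A_{F_0,f}^\times/F_0^\times$ acts continuously on $\MM$ through the centre of $G$. By class field theory, there is thus a character $\psi$ with $\psi(\gamma)=c_\gamma$ for all Frobenius elements as in Proposition \ref{wedhorn}. Twist the action of $\Gamma$ on $\HH$ by $\psi^{-1}$. By that proposition and the density of Frobenius elements, the action of any $\gamma\in\Gamma$ on $\HH$ is killed by the characteristic polynomial of $\mathbf r(\gamma)$.

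We first consider a generic point $\eta$ of $\TT_x$, following \cite{Ne}. Let $\mathbf G$ be the Zariski closure of the image of $\Gamma$ in $\GL(\HH_\eta)\times\prod\GL_n$. The above identity holds on all of $\mathbf G$. Hence the kernel $\mathbf U$ of the second projection is unipotent, and $\mathbf G=\mathbf U\rtimes\prod\GL_n$ by Lemma \ref{monodromy}. All the weights of $\prod\GL_n$ on $\HH_\eta$ are weights of $\mathbf r$. Since $\mathbf r$ is minuscule, $\HH_\eta$ is a sum of copies of $\mathbf r$ as a representation of this subgroup.

In particular, the centre of $\prod\GL_n$ acts trivially on $\Lie\mathbf U$. If $\mathbf U\ne1$, then $\Lie\mathbf U$ has a zero weight, and so some $u\ne1$ in $\mathbf U$ commutes with the diagonal torus. For a general diagonal $s$, the element $us$ is then not semisimple on $\HH_\eta$, and yet is killed by a separable polynomial. Thus $\mathbf U=1$.

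Let $Q$ be the total ring of fractions of $\TT_x$. We have shown that the action of $\Gamma$ on $\HH\otimes Q$ comes from an action of $\End_Q(\mathbf r)$. Let $\mathcal A$ be the $\TT_x$-algebra of those elements of $\End_{\TT_x}(\mathbf r)$ which preserve the submodule $\HH_x$. By Morita equivalence, it suffices to show that $\mathcal A=\End_{\TT_x}(\mathbf r)$.

Let $\gamma$ be a Frobenius element above a completely split prime, such that $\mathbf r(\gamma)$ has distinct eigenvalues at every generic point. These elements are dense in $\Gamma$, by Lemma \ref{monodromy} and the connectedness of $\prod\GL_n$. For such a $\gamma$, the algebra $\mathrm H_M\otimes_{\mathrm H_G}Q$ is \'etale and is generated by the element which acts as $\gamma$. So an element $\varphi\in\mathrm H_M$ acts by $\varphi_I$ on the eigenspace of $\gamma$ indexed by $I$. Taking $\varphi_I=\sum_{i\in I_\tau}t_{\tau,i}$, we find that $\varphi$ acts as $D_\tau(\brho^\tau(\gamma))$. But $\varphi$ preserves $\HH_x$, and therefore
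\[
D_\tau(\brho^\tau(\gamma))\in\mathcal A.
\]
The map $D_\tau$ is linear. As $\rho^\tau$ is absolutely irreducible, Nakayama's lemma shows that the matrices $\brho^\tau(\gamma)$ span $\mathfrak{gl}_n(\TT_x)$. Hence $\mathcal A$ contains $D_\tau(\mathfrak{gl}_n(\TT_x))$ for every $\tau$. These generate $\End_{\TT_x}(\mathbf r)$, because $\bigotimes\bigwedge^m$ is an absolutely irreducible representation of $\prod\mathfrak{gl}_n$.
\end{proof}

\subsection{The Sen operator}
Let $H$ be the generalized $x$-eigenspace in $e\sH(\lambda)_C$. By Lemma \ref{riesz}, it consists of locally analytic vectors, and so $Z_M$ acts on it.

\begin{prop}\label{summand}
The $Z_M$-module $H$ has a one-dimensional direct summand whose character $\kappa\in W\nu$ is $M$-regular.
\end{prop}

\begin{proof}
Let $\Lambda$, $\widehat\TT$ and $\cH$ be obtained from $\Lambda_0[1/p]$, $\TT[1/p]$ and $\HH[1/p]$ by extending scalars to $C$ and completing at $x$. Then $\widehat\TT$ is reduced, and $\cH$ is finite free over $\Lambda$. The quotient $\cH/\m_\Lambda^j\cH$ is the generalized $x$-eigenspace in $e\sH(Y)_C$, where $Y_C$ is dual to $\Lambda/\m_\Lambda^j$. By Lemma \ref{riesz}, $Z_M$ acts on $\cH$, and $H=\cH/\m_\Lambda\cH$. The elements of $\cH$ are highest weight vectors, so $Z_G$ acts through the universal deformation $\boldsymbol\nu\in\mathfrak t^*(\Lambda)$ of $\nu$.

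We form Sen operators modulo $\m_\Lambda^j$ and pass to the limit. Let $\Theta_\tau\in\mathfrak{gl}_n(\widehat\TT)$ be the Sen operator of $\brho^\tau$, normalized so that $\epsilon$ has operator $1$, plus the scalar $(n-1)/2$. By Lemma \ref{flag}, it is upper triangular in a suitable basis, with diagonal entries $\boldsymbol\nu_{\tau,i}$. By Proposition \ref{morita}, the Sen operator of $\cH$ is $\sum_\tau D_\tau(\Theta_\tau)$ plus a scalar.

Consider a generic point of $\widehat\TT$, and put $s_I=\sum_\tau\sum_{i\in I_\tau}\boldsymbol\nu_{\tau,i}$. The eigenvalues of the Sen operator of $\cH$ form a translate of the set $\{s_I\}$. The characters of $Z_M$ above $\boldsymbol\nu$ are also indexed by families of subsets. Passing to complements if necessary, we can index them so that the values of the element in Theorem \ref{sen}(2) form a translate of the corresponding set of sums. The first set is contained in the second, and they have the same cardinality, so they are equal.

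The $\boldsymbol\nu_{\tau,i}$ are linearly independent, and each occurs in some but not all of the sums. So the two translations are equal, and the indexings agree. It follows that the element of $Z_M$ with values $\sum_{i\in I_\tau}\boldsymbol\nu_{\tau,i}^j$ acts on $\cH$ as $D_\tau(\Theta_\tau^j)$. These elements generate $Z_M$ over $Z_G$.

Now reduce modulo $\m_\Lambda$, so that $H=\mathbf r\otimes\overline{\mathcal M}$, for a nonzero module $\overline{\mathcal M}$ of finite length. After a change of basis, $\Theta_\tau$ is block diagonal. Since no weight occurs three times, its blocks are either scalars of size one, or of the form
\[
\begin{pmatrix}\nu_{\tau,i}&b_{\tau,i}\\0&\nu_{\tau,i}\end{pmatrix}
\]
in positions $i,i+1$. As $\rho$ is Hodge--Tate, each $b_{\tau,i}$ lies in the maximal ideal.

There are at most $a$ blocks of size two, and $a\le m\le n-a$. We can therefore choose $I$ such that, for each of these blocks, $I_\tau$ contains $i+1$ and not $i$. Let $\kappa$ be the corresponding character of $Z_M$. It is $M$-regular, because $I_\tau$ separates every pair of equal entries.

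Let $e_I$ be the corresponding basis vector of $\mathbf r$. Choose $\xi\ne0$ in the socle of $\overline{\mathcal M}$, and a linear form $\xi^*$ with $\xi^*(\xi)=1$. The vector $e_I\otimes\xi$ is a $\kappa$-eigenvector, because the $b_{\tau,i}$ kill $\xi$. The form $e_I^*\otimes\xi^*$ is also a $\kappa$-eigenvector, because the off-diagonal part of $D_\tau(\Theta_\tau^j)$ replaces an index $i+1$ by $i$, and so never produces $e_I$. The form takes the value $1$ on the vector, which gives the splitting.
\end{proof}

\section{The Main Result}\label{result}

\subsection{The statement}

\begin{thm}\label{special}
Theorem \ref{main} holds if $F$ is as in \S\ref{notation}, $\rho^c\cong\rho^\vee\epsilon^{1-n}$, and $\rho$ is unramified outside a finite set $S_0$ of rational primes which contains $p$ and consists of primes split in $F_0$.
\end{thm}

Let $S$ consist of $S_0$ and the primes ramified in $F$. We first deduce from the lifting theorems of Geraghty \cite{Ge} and Thorne \cite{Th1} that $\rho$ is $p$-adically automorphic.

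\begin{prop}\label{promodular}
For sufficiently small $K^p$, a homomorphism $x$ as in \S\ref{galois} exists.
\end{prop}

\begin{proof}
Extend $\rho$ to a homomorphism from $G_{F^+}$ to the group $\cG_n$ of \cite{CHT}. It is odd, since its reduction is automorphic and $p>2$. Let $\cR$ be the complete local $\cO$-algebra which classifies the deformations of its reduction, with fixed multiplier and unramified outside $S_0$, together with lifts of the $\overline\chi_{v,i}$ satisfying (\ref{ordinary}).

By Lemma \ref{flag}, the completion of $\cR[1/p]$ at $\rho$ classifies deformations of $\rho$ together with its flags. The tangent and obstruction spaces of this problem are the groups $H^1$ and $H^2$ of the fibre of
\[
R\Gamma(G_{F^+,S_0},\ad\rho)\longrightarrow\bigoplus_vR\Gamma(G_{F_v},\ad\rho/\mathfrak b_v),
\]
where $\mathfrak b_v$ is the stabilizer of the flag. By Poitou--Tate duality, $H^3$ vanishes, as $H^0(\ad\rho(1))=0$. The Euler characteristic formulae give
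\[
h^1-h^2\ge g\,\frac{n(n+1)}2-g\,\frac{n(n-1)}2=gn.
\]
So $\rho$ lies on an irreducible component $\Spec\cR'$ of $\Spec\cR$, with $\cR'$ a domain of dimension at least $gn+1$. By Lemma \ref{flag}, flags with the given characters exist at its generic point, and hence at all its points.

Let $\Lambda_U$ be the Iwasawa algebra of the part of $T_1$ which lies in $U$. It has dimension $gn+1$. We claim that $\cR'$ is finite over $\Lambda_U$; compare \cite[\S\S1--2]{AC}. Make a soluble base change as in the proof of \cite[Theorem 9.1]{Th1}, after which $\rbar$ is trivial at the bad places, the ramification away from $p$ is unipotent, and the local degrees at $p$ exceed $n(n-1)/2+1$. Under the last condition, Geraghty's local ring contains every lift with a flag \cite[\S3]{Th2}. Thus $\cR'$ receives a map from the ordinary deformation ring over the larger field, which is finite over its Iwasawa algebra by \cite[Corollary 8.7]{Th1}. This map is finite, by \cite[Lemma 1.2.3]{BLGGT} and because the values of the characters are roots of characteristic polynomials. This proves the claim.

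Hence $\Spec\cR'$ surjects onto $\Spec\Lambda_U$. Its points $y$ of regular dominant algebraic weight with $\Delta_\ell(y)\ne0$ are Zariski dense. By the ordinary lifting theorem in regular weight \cite[Theorem 9.1]{Th1}, whose residual hypotheses are our third and fourth assumptions, each $\rho_y$ comes from an ordinary conjugate self-dual cuspidal representation.

These representations are unramified outside $S_0$, and their conductors are bounded in terms of $\rbar$. By \cite[Theorem 2.5.2]{Mok}, they descend to cuspidal representations of $U$ with a common tame level and with discrete series at infinity. The locally symmetric space of $U$ is open and closed in $X_K(\mathbb C)$, compatibly with the Hecke operators of $U$ at split primes. By (\ref{control}), for a fixed $K^p$, every $y$ therefore comes from a point of $\TT$ whose weight is trivial on $\mathbb G_m$.

The quotient of $\TT$ defined by this last condition is finite over $\Lambda_U$. So its spectrum has closed image in the space of all deformations of $\rbar$ unramified outside $S$, together with local characters. This image contains the points $y$, and so it contains $(\rho,(\chi_{v,i}))$.
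\end{proof}

\subsection{Classicality}
By Lemma \ref{transfer}, the following result completes the proof of Theorem \ref{special}. It uses no assumption on $\rbar$ other than absolute irreducibility.

\begin{thm}\label{classical}
Let $x$ be as in \S\ref{galois}. Then its restriction to $\TT^S$ is classical.
\end{thm}

\begin{proof}
Take $\kappa$ as in Proposition \ref{summand}, and $\bR'$ as in Proposition \ref{translation}. Consider the bounded complex of $R\otimes\TT^S$-modules
\[
\mathbf K=R\Hom_\g(P,\bR')[1/\Delta].
\]
Each $\widetilde H^j$ is a finite sum of localizations at maximal ideals of $\TT^S$. By prime avoidance, there is an $h\in\TT^S$ with $x(h)=0$ which is invertible on the complement of $\widetilde H^j_\m$, for every $j$. Replacing $h$ by a power, we may assume that it kills $H$.

\emph{Step 1: $h$ is invertible on $H^b(\mathbf K)$ for $b\ne d$.} Consider the spectral sequence
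\[
E_2^{i,j}=\Ext^i_\g(P_\nu,(\widetilde H^j\widehat\otimes C)^\la)[1/\Delta]\Longrightarrow\Ext_\g^{i+j}(P_\nu,\bR\cF)[1/\Delta].
\]
The $\Ext$ groups from a Verma module are $\Lie B$-cohomology groups. By the Poincar\'e lemma, they vanish in positive degrees on $C^\la(K_1,C)$. Lemma \ref{injective} now shows that $E_2^{i,j}=0$ for $j<d$, and that the $\m$-part of $E_2^{i,j}$ vanishes unless $(i,j)=(0,d)$. So no differential meets $E^{0,d}$, and $h$ is invertible on all the other terms. This proves the assertion. It also shows that $H^d(\mathbf K)=(E_2^{0,d})_\kappa$.

\emph{Step 2: $H_\kappa$ is a direct summand of $H^d(\mathbf K)$.} The action of $\Lie B$ on $P_\nu$ integrates to $B$, and so $B(\QQ_p)$ acts smoothly on $E_2^{0,d}$. The $B_1$-invariants are a direct summand. By the vanishing just proved, their $\m$-part has a filtration with quotients $\sH^\la(\lambda')[1/\Delta]$, for $\lambda'\in W\nu-\varrho$, with $\lambda'=\lambda$ at the top.

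The operator $\lambda(t)\sum_uut$ acts on these quotients as $(\lambda/\lambda')(t)U_t$. If $\lambda'\ne\lambda$, then $\lambda-\lambda'$ is a nonempty sum of positive roots, and so $|(\lambda/\lambda')(t)|<1$. Subtract the unit $x(U_t)$ from the operator. By Lemma \ref{riesz}, the result is bijective on every quotient but the top one. On the top one, it is the direct sum of a bijection and a nilpotent operator on a finite-dimensional space.

It follows that this finite-dimensional space lifts uniquely to a direct summand on which the operator is nilpotent. Hence $H$ lifts to a direct summand of $E_2^{0,d}$. The splitting is defined by $B(\QQ_p)$ and $\TT^S$, and so it respects $Z_M$. By Proposition \ref{translation}(2), $H_\kappa$ is a direct summand of $H^d(\mathbf K)$ over $R\otimes\TT^S$. By Proposition \ref{summand}, the $R$-module $H_\kappa$ has $C$ as a direct summand.

\emph{Step 3: the contradiction.} By Step 1, the cone of $h$ on $\mathbf K$ is isomorphic to the cone of $h$ on $H^d(\mathbf K)[-d]$. By Step 2, it has $H_\kappa[-d]$ as a direct summand in the derived category of $R\otimes\TT^S$-modules. The groups $\Ext^i_R(C,H_\kappa)$ are nonzero for all $i\ge0$, and are supported at $x$. Therefore the localization at $x$ of
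\[
R\Hom_R(C,\mathbf K)=R\Hom_\g(C\otimes_R^LP,\bR')[1/\Delta]
\]
has cohomology in infinitely many degrees.

On the other hand, this cohomology is the abutment of a spectral sequence with terms $\Ext^i_\g(\mathrm{Tor}_j^R(C,P),\bR')[1/\Delta]$. These vanish for $i$ outside a fixed finite interval, since $U(\g)$ has finite global dimension. If $x$ were not classical, then their localizations at $x$ would also vanish for $j>\dim R$, by Lemma \ref{soergel} and Proposition \ref{translation}(1). This is a contradiction.
\end{proof}

\section{The general case and the Sato--Tate conjecture}\label{general}

\subsection{Descent}
We now drop the assumptions of \S\ref{notation}.

\begin{lem}\label{descent}
Let $F'/F$ be a soluble Galois extension of totally real or CM fields, and let $\rho$ be a polarized representation of $G_F$. If $\rho|_{G_{F'}}$ is absolutely irreducible and automorphic, then $\rho$ is automorphic.
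\end{lem}

\begin{proof}
We argue as in \cite[Lemma 1.4]{BLGHT}, and may assume that $F'/F$ has prime degree. The cuspidal representation $\Pi'$ associated to $\rho|_{G_{F'}}$ is Galois invariant, so it is the base change of a cuspidal $\Pi$ \cite{ArCl}. Then $\Pi$ is algebraic and weakly regular. The Asai or square $L$-function of $\Pi'$ which expresses oddness is a product of twists of such $L$-functions of $\Pi$. One of the factors has a pole at $s=1$, and this says that $\Pi$ is essentially (conjugate) self-dual and odd. So $\Pi$ has a Galois representation. It agrees with $\rho$ on $G_{F'}$, and is therefore a twist of $\rho$ by a character of $\mathrm{Gal}(F'/F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For all but finitely many imaginary quadratic fields in which $p$ splits, the hypotheses are preserved when $F$ is replaced by its composite with that field. By Lemma \ref{descent}, we are free to make such replacements. We first make $F$ a CM field. Twisting by an algebraic character \cite[\S A.2]{BLGGT}, we may then assume that $\rho^c\cong\rho^\vee\epsilon^{1-n}$.

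Now choose $F_0\not\subset F$ which is split at $p$, and at all primes where $F$ or $\rho$ ramifies. Put $F'=FF_0$. Then $F'^+\ne\QQ$, and $F'/F'^+$ is unramified at all finite places, since $F'=F'^+F=F'^+F_0$. Theorem \ref{special} applies over $F'$.
\end{proof}

\subsection{Elliptic curves}

\begin{proof}[Proof of Theorem \ref{ST}]
Let $K$ be quadratic over the totally real field $L$, and let $A/K$ be the curve. By \cite{BLGHT} and \cite{ACC}, we may assume that $K$ is neither totally real nor CM. Then $K$ lies in no CM field.

Let $F$ be a CM field containing $L$, and put $K'=KF$. We first prove the conjecture for $A$ over $K'$. Let $\gamma$ and $c$ generate the Galois groups of $K'$ over $F$ and over $KF^+$, respectively. Fix $r\ge1$, and put $n=2r+2$. By Serre's open image theorem, and because supersingular primes have density zero, we can choose a prime $p\ge2(n+1)$ such that
\begin{itemize}
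\item $p$ splits completely in $K'$,
\item $A$ has good ordinary reduction at all primes above $p$,
\item the image of $G_{K'}$ on $A[p]$ contains $\mathrm{SL}_2(\mathbb F_p)$.
\end{itemize}
Let $\sigma$ be the representation of $G_{K'}$ on $\mathrm{Sym}^rH^1(A_{\overline\QQ},\QQ_p)$.

We shall twist $\sigma$ by characters $\theta$ of odd order with $\theta\theta^c=1$. These can be prescribed at finitely many places split over $KF^+$, one from each conjugate pair, by applying the Grunwald--Wang theorem to $\theta_0$ and taking $\theta=\theta_0/\theta_0^c$. For such a $\theta$, the representation $\sigma\theta$ extends to a homomorphism $G_{KF^+}\to\cG_{r+1}$ with multiplier $\epsilon^{-r}\delta^{r+1}$, where $\delta$ is the character of $F/F^+$. By \cite[\S2.1]{CHT}, $\Ind_{K'}^F(\sigma\theta)$ is polarized with the same multiplier, which is totally odd. At each place above $p$ it is a sum of two ordinary representations. It is thus Hodge--Tate and triangular, with weights $0,0,1,1,\dots,r,r$.

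Choose one such character $\eta$, of prime order $q>r+1$ with $q\ne p$, such that $\eta/\eta^\gamma$ is ramified at a place prime to $p$ where $A$ and $A^\gamma$ have good reduction. The reductions of $\Ind(\sigma\eta)$ and $\Ind(\sigma\eta/\eta^\gamma)$ are then absolutely irreducible on $G_{F(\zeta_p)}$. By \cite[Proposition 3.3.1]{BLGGT}, they become ordinarily automorphic over Galois CM extensions $F_1$ and $F_2$ of $F$. We may take these to be linearly disjoint from the fields cut out by the reductions and $\zeta_p$.

Next choose such a character $\chi$ of $p$-power order, for which $\chi/\chi^\gamma$ has order greater than both degrees $[F_i:F]$ on every inertia group above $p$. Put $\theta=\eta\chi$, and
\[
\rho_1=\Ind_{K'}^F(\sigma\theta),\qquad\rho_2=\Ind_{K'}^F(\sigma\theta/\theta^\gamma).
\]
Twisting by $\chi$ does not change the reductions, and it makes the diagonal characters at $p$ distinct over $F_i$. So $\rho_i|_{G_{F_i}}$ satisfies the first four assumptions of Theorem \ref{main}.

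For the fifth, suppose that $\rho_i$ becomes reducible over a CM field $F''$, which we may take to be Galois over $F$. The extension $K'F''/F''$ is quadratic and $\sigma$ is strongly irreducible, so the two constituents of $\rho_i$ over $K'F''$ must be isomorphic. Comparing their determinants shows that $\eta/\eta^\gamma$ is trivial on $G_{K'F''}$. But $\gamma$ is central in $\mathrm{Gal}(K'F''/F)$, so it fixes this character. It also inverts it, which is absurd for a character of order $q$.

Theorem \ref{main} and Lemma \ref{descent} now show that $\rho_i$ is automorphic over every subfield of $F_i/F$ over which $F_i$ is soluble. To remove the twist, we use a Rankin--Selberg product, in the spirit of \cite{HST}. We have
\[
\rho_1\otimes\Ind_{K'}^F\theta^{-1}=\Ind_{K'}^F\sigma\ \oplus\ \rho_2,
\]
and therefore, for partial $L$-functions,
\[
L(\sigma,s)=L(\rho_1\otimes\Ind\theta^{-1},s)\,/\,L(\rho_2,s).
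\]
The representation $\Ind\theta^{-1}$ has dimension $2<n$, and over every field it corresponds to an isobaric automorphic representation. By Brauer induction, the right side is a product of integral powers of Rankin--Selberg $L$-functions of pairs of cuspidal representations of different degrees. It is thus meromorphic, and is holomorphic and nonzero for $\mathrm{Re}\,s\ge1+r/2$ \cite{Shd}. Since $r$ was arbitrary, Serre's criterion \cite[Appendix to Chapter I]{Se} gives the conjecture over $KF$.

In other words, equidistribution holds along the primes of $K$ which split completely in $KF$, for every CM field $F\supset L$. Take $j$ imaginary quadratic fields which generate an extension of $K$ of degree $2^j$. By inclusion and exclusion, equidistribution holds along the primes of $K$ which split in at least one of them. These have density $1-2^{-j}$, and we let $j$ tend to infinity.
\end{proof}

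\end{document}
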